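# A diagrammatic categorification of quantum affine $\mathfrak{gl}_n$ at every level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a 2-category whose Grothendieck ring is an integral form of the idempotented quantum affine algebra $\dot{\mathbf U}(\widehat{\mathfrak{gl}}_n)$, at all levels and with all its imaginary generators. We also categorify its integrable highest weight modules. The 2-category is one member of a family: we categorify the semistable subalgebra of any symmetric quantum Kac–Moody algebra, for any stability function and over any field.

## 1. Introduction

Quantum Kac–Moody algebras were categorified by Khovanov and Lauda [KL1, KL2, KL3] and by Rouquier [Ro]. Quantum affine $\mathfrak{gl}_n$ is not a Kac–Moody algebra. Besides its Chevalley generators it has imaginary generators $z_r^\pm$ for all $r\ge1$ [Sch, Hu]. With these included, it maps onto every affine $q$-Schur algebra $\widehat{\mathbf S}(n,r)$ [DDF].

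Mackaay and Thiel categorified $\widehat{\mathbf S}(n,r)$ for $2<r<n$, where no imaginary generator is needed [MT1], and for $r=n$ [MT2]. In the second case they adjoined an invertible 1-morphism $\mathcal E_\delta$, which they controlled by passing from $n$ to $n+1$. They left open the categorification of the ambient quantum affine algebra.

Schur algebras only see level zero, where the $z_r^\pm$ are central. At other levels these elements generate a Heisenberg algebra. In this paper we treat all levels at once. We also pass from $n$ to $n+1$, but we use resolutions instead of a quotient.

Let $\mathcal U$ be the 2-category of a symmetric Kac–Moody algebra, and let $\theta$ be a real linear form on the root lattice. Each quiver Hecke algebra $R_\alpha$ with $\theta(\alpha)=0$ has a semistable quotient $C_\alpha$. Resolving the projective $C_\alpha$-modules over $R_\alpha$ gives complexes of upward diagrams. These complexes and their adjoints generate an additive sub-2-category $\mathcal U^\theta$ of the homotopy category $K^b(\mathcal U)$.

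We prove that $\mathcal U^\theta$ has no morphisms of nonzero homological degree and admits a triangular decomposition (Theorem 4.5). We then show that its *split* Grothendieck ring is the semistable subalgebra of $\dot{\mathbf U}$ (Theorem 5.2). For $\widehat{\mathfrak{sl}}_{n+1}$ and a suitable $\theta$, that subalgebra is $\dot{\mathbf U}(\widehat{\mathfrak{gl}}_n)$ (Theorem 5.3). Hence this algebra has a basis with positive structure constants at every level. Its integrable highest weight modules, including the Fock space, are categorified with all generators acting by biadjoint functors (Theorem 5.4).

Several ingredients have precedents.

- The algebras $C_\alpha$ are semicuspidal algebras [McN, KM, TW], or steadied quotients [We1]. Proposition 3.4 is a version of the affine stratification theorems in [McN, KM]. Its proof imitates the Euler class argument of Atiyah and Bott [AB].
- The passage from $n$ to $n+1$ goes back to Deng and Du [DD]. For the Chevalley generators it was categorified by Maksimau [Mak]; see also [McT].
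- Two-term complexes for real roots occur in the categorified braid group action [ALLR], and Heisenberg generators were related to Kac–Moody actions by Cautis and Licata [CL].
- Lemma 4.1 is a functorial form of the triangular bases of [Br2], and Lemma 2.2 follows the method of [SVdB].
- The imaginary generators have been made to act on categorified Fock spaces [ShV, SW]. We know of no earlier 2-category categorifying the whole algebra at nonzero level.

Three limitations should be stated. We use the Hall algebra version of quantum affine $\mathfrak{gl}_n$, whereas the question in [MT2] is phrased with Green's extended algebra. Our 2-morphisms are homotopy classes of matrices of Khovanov–Lauda diagrams; we give a normal form for them but no finite list of relations. Finally, we do not identify our positive basis with a canonical basis defined by a bar involution.

## 2. Quantum algebras

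### 2.1. Kac–Moody algebras

Fix a finite graph without loops, with vertex set $I$ and $d_{ij}$ edges between $i$ and $j$. Put $Q^+=\bigoplus_i\mathbb N\alpha_i$ and $(\alpha_i,\alpha_j)=2\delta_{ij}-d_{ij}$. Write $|\alpha|$ for the height of $\alpha$. Choose a weight lattice $X$ in which the simple roots are linearly independent.

Let $\mathbf U$ be the quantum group over $\mathbb Q(q)$, with generators $E_i,F_i,K_\alpha$ and coproduct
$$\Delta(E_i)=E_i\otimes1+K_{\alpha_i}^{-1}\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_{\alpha_i}+1\otimes F_i .$$
Its idempotented form is $\dot{\mathbf U}$. A subscript $\mathcal A=\mathbb Z[q,q^{-1}]$ denotes Lusztig's integral form.

For $x\in\mathbf U^+$ write $\Delta(x)=\sum x_1K^{-1}_{\operatorname{wt}x_2}\otimes x_2$ and put $r(x)=\sum x_1\otimes x_2$. Let $r_{\beta,\gamma}$ be the component of $r$ of biweight $(\beta,\gamma)$. Lusztig's symmetric form on $\mathbf U^+$ makes $r$ adjoint to multiplication. This form is anisotropic, because the canonical basis is almost orthonormal [Lu, Ch. 14]. Its restriction to any subspace is therefore nondegenerate.

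Let $\Omega$ be the ring anti-involution with $\Omega(E_i)=F_i$, $\Omega(K_\alpha)=K_\alpha^{-1}$ and $\Omega(q)=q^{-1}$. It satisfies $\Delta\Omega=(\Omega\otimes\Omega)\Delta^{\rm op}$. Let $\omega\colon\mathbf U^-\to\mathbf U^+$ be the algebra isomorphism $F_i\mapsto E_i$.

### 2.2. Semistable subalgebras

Fix an additive map $\theta\colon Q^+\to\mathbb R$.

**Definition 2.1.** Put
$$\mathbf U^+_\theta=\bigoplus_{\theta(\alpha)=0}\{x\in\mathbf U^+_\alpha : r_{\beta,\alpha-\beta}(x)=0\text{ whenever }\theta(\beta)>0\},$$
$$\dot{\mathbf U}^\theta=\bigoplus_{\lambda\in X}\mathbf U^+_\theta\,\Omega(\mathbf U^+_\theta)\,1_\lambda .$$
Define $\dot{\mathbf U}^\theta_{\mathcal A}$ in the same way from $\mathbf U^+_\theta\cap\mathbf U^+_{\mathcal A}$.

Let $r^0$ be the sum of the $r_{\beta,\gamma}$ with $\theta(\beta)=0$. The map $r$ is coassociative, and it is multiplicative for the twisted product on $\mathbf U^+\otimes\mathbf U^+$. Hence $\mathbf U^+_\theta$ is a subalgebra, and $r^0$ is a homomorphism from it to its twisted tensor square.

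Call a homogeneous $x\in\mathbf U^+_\theta$ of nonzero weight *primitive* if $r^0(x)=x\otimes1+1\otimes x$. Equivalently, $x$ is orthogonal to all products of two elements of $\mathbf U_\theta^+$ of nonzero weight. By anisotropy the primitive elements generate $\mathbf U^+_\theta$, and a primitive sum of such products is zero.

The bar involution and the reversal of words each flip $r$, up to powers of $q$ [Lu, §1.2]. So $\omega\Omega$ preserves $\mathbf U_\theta^+$ and its primitive elements.

**Lemma 2.2.** *Let $x,x'$ be primitive, of weights $\alpha,\alpha'$. Then*
$$[x,\Omega(x')]=c\,(K_\alpha-K_\alpha^{-1}).$$
*Here $c=0$ if $\alpha\ne\alpha'$. If $\alpha=\alpha'$, then $c$ is a nonzero multiple of $(x,\omega\Omega(x'))$.*

*Proof.* Put $y=\Omega(x')$. Since $\mathbf U$ is a quotient of a Drinfeld double,
$$yx=\sum\varphi'(x_{(1)},y_{(1)})\,x_{(2)}y_{(2)}\,\varphi''(x_{(3)},y_{(3)}).$$
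Here $\varphi'$ and $\varphi''$ are the Drinfeld pairing and its convolution inverse, in some order. On $\mathbf U^+_\alpha\times\mathbf U^-_{-\alpha}$ the Drinfeld pairing is a nonzero multiple of $(x,\omega y)$.

In a nonzero term, $x_{(1)}$ and $y_{(1)}$ have opposite weights $\pm\beta$. We have $\theta(\beta)\le0$, because $x_{(1)}$ is a first factor of $x$. We have $\theta(\beta)\ge0$, because $y_{(1)}$ comes from a last factor of $x'$. The same argument applies to the third factors, so only $r^0$ contributes.

By primitivity, $yx-xy=aK_\alpha+bK_\alpha^{-1}$, where $a$ and $b$ are the two pairings of $x$ with $y$. Applying the counit gives $a+b=0$. $\square$

### 2.3. Quantum affine $\mathfrak{gl}_n$

Let $n\ge2$, and take the cycle with vertices $1,\dots,n+1$. Put
$$\theta(\alpha_{n+1})=1,\qquad\theta(\alpha_n)=-1,\qquad\theta(\alpha_i)=0\quad(i<n).\tag{2.1}$$
The roots $\beta_i=\alpha_i$ for $i<n$ and $\beta_n=\alpha_n+\alpha_{n+1}$ have the Cartan matrix of $\widehat{\mathfrak{sl}}_n$. Their sum is the imaginary root $\delta$.

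For $\lambda\in X$ put $\lambda_i=(\alpha_i+\dots+\alpha_n,\lambda)$, and let $k=(\delta,\lambda)$ be the level. Then
$$(\beta_i,\lambda)=\lambda_i-\lambda_{i+1}\quad(i<n),\qquad(\beta_n,\lambda)=k+\lambda_n-\lambda_1 .$$
In this way the weight lattice of $\widehat{\mathfrak{sl}}_{n+1}$ is that of $\widehat{\mathfrak{gl}}_n$.

**Definition 2.3.** The $\mathbb Q(q)$-algebra $\dot{\mathbf U}(\widehat{\mathfrak{gl}}_n)$ has orthogonal idempotents $1_\lambda$ for $\lambda\in X$. Its generators are $e_i,f_i$ of weights $\pm\beta_i$ for $1\le i\le n$, and $z_r^\pm$ of weights $\pm r\delta$ for $r\ge1$. The relations are as follows.

1. The $e_i,f_i$ satisfy the relations of $\dot{\mathbf U}(\widehat{\mathfrak{sl}}_n)$.
2. Each $z_r^\pm$ commutes with all $e_i$ and $f_i$, and with the $z_s^\pm$ of the same sign.
3. $[z_r^+,z_s^-]1_\lambda=\delta_{rs}[rk]\,1_\lambda$.

Other normalizations of the last relation differ by a rescaling of the $z_r^-$.

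## 3. A diagrammatic categorification of $\dot{\mathbf U}^\theta$

We return to an arbitrary graph and an arbitrary $\theta$, and work over any field $\Bbbk$. Modules are graded and finitely generated. We write $\mathrm{HOM}$ for morphisms of all degrees, and omit grading shifts that depend only on weights.

Let $R_\alpha$ be the quiver Hecke algebra for polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)=\pm(u-v)^{d_{ij}}$, $i\neq j$. Its generators are idempotents $e(\mathbf i)$, dots $x_a$ and crossings $\psi_a$. It has an anti-involution fixing these generators. Its graded pieces are finite-dimensional, and vanish in sufficiently negative degrees.

For a sequence $\pi=(\gamma_1,\dots,\gamma_m)$ with sum $\alpha$, let $R_\pi=\bigotimes_jR_{\gamma_j}\subset R_\alpha$, with unit $e_\pi$. Let $\mathcal P$ be the monoidal category of projective modules under the induction product $\circ$. We use the following facts [KL1, KL2].

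**(R1)** The right $R_\pi$-module $R_\alpha e_\pi$ is free on the elements $\psi_we_\pi$, where $w$ runs over the shuffles. Thus induction and restriction are exact and preserve projectives.

**(R2)** The last step of the Mackey filtration is a natural surjection $\operatorname{Res}_{\alpha,\beta}(N\circ M)\to M\boxtimes N$, for $M$ of weight $\alpha$ and $N$ of weight $\beta$. Its kernel consists of the Mackey terms in which the two groups of strands do not cross completely.

**(R3)** The right adjoint of induction is $\operatorname{Res}_{\beta,\gamma}$. Its left adjoint ${}^*\!\operatorname{Res}_{\beta,\gamma}$ is $\operatorname{Res}_{\gamma,\beta}$ followed by the swap of factors. This is [LV, Thm. 2.2], applied to finite-dimensional quotients and extended degree by degree.

**(R4)** Simple modules are absolutely simple. We have $K_0(\mathcal P)=\mathbf U^+_{\mathcal A}$, and restriction induces $r$.

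Let $\mathcal U$ be the graded, additive, idempotent complete Kac–Moody 2-category for the same polynomials. We use its cyclic form [BHLW, Br1]. A *word* is a composite of 1-morphisms $\mathcal E_i$ and $\mathcal F_i$.

**(U1)** Upward diagrams give a monoidal functor $P\mapsto\mathcal E_P$ on $\mathcal P$. Rotation gives a contravariant functor $P\mapsto\mathcal F_P$. The 1-morphisms $\mathcal E_P$ and $\mathcal F_P$ are biadjoint up to shift, and morphisms slide along cups and caps.

**(U2)** The ring $\Pi=\mathrm{END}(\mathbf 1_\lambda)$ of bubbles is nonnegatively graded, with $\Bbbk$ in degree zero. The $\mathrm{HOM}$ space between two words is free over $\Pi$. A basis is obtained by choosing one diagram without double crossings or self-crossings for each matching of the endpoints, and placing any number of dots at one chosen point of each strand. Moreover $K_0(\mathcal U)=\dot{\mathbf U}_{\mathcal A}$ [KL3, We2].

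**(U3)** The sideways crossings between $\mathcal E_i\mathcal F_j$ and $\mathcal F_j\mathcal E_i$ are invertible if $i\ne j$. If $i=j$, they are invertible modulo 2-morphisms that factor through sums of shifts of $\mathbf 1_\lambda$. Hence every word is a summand of a sum of shifted words that are no longer and have all letters $\mathcal E$ on the left. The same holds with all letters $\mathcal E$ on the right.

We extend $\mathcal E$ and $\mathcal F$ to bounded complexes, with the usual sign rule. Then $[\mathcal F_A]=\Omega([A])$, as one checks on monomials.

The *slope* of $\alpha\ne0$ is $\theta(\alpha)/|\alpha|$. A sequence $\mathbf i$ is *semistable* if no nonempty prefix has larger slope than $\mathbf i$ itself, and *unstable* otherwise. Put
$$C_\alpha=R_\alpha/\langle e(\mathbf i):\mathbf i\text{ unstable}\rangle,\qquad C_0=\Bbbk .$$

**Definition 3.1.** Let $\mathcal C\subset K^b(\mathcal P)$ consist of the complexes quasi-isomorphic to projective $C_\alpha$-modules placed in degree zero, for $\theta(\alpha)=0$.

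The 2-category $\mathcal U^\theta$ is the smallest full sub-2-category of $K^b(\mathcal U)$ that contains $\mathcal E_A\mathbf 1_\lambda$ and $\mathcal F_A\mathbf 1_\lambda$ for all $A\in\mathcal C$ and $\lambda\in X$, and is closed under composition, grading shifts, direct sums and summands.

We do not close under cones or homological shifts. By (U1), every 1-morphism of $\mathcal U^\theta$ has both adjoints in $\mathcal U^\theta$.

**Remark 3.2.** For (2.1), the Chevalley generator of weight $\beta_n$ is the complex
$$\mathcal E_{n+1}\mathcal E_n\{1\}\longrightarrow\mathcal E_n\mathcal E_{n+1}$$
given by the crossing. The semistable sequence $(n,n-1,\dots,1,n+1)$ gives a complex of weight $\delta$ whose last term is $\mathcal E_n\cdots\mathcal E_1\mathcal E_{n+1}$. In a Schur quotient, unstable words vanish at the weights $(\lambda,0)$. There the two complexes reduce to their last terms, which are the images of $\mathcal E_n$ and $\mathcal E_{+\delta}$ under the 2-functor $\mathcal I_n$ of [MT2].

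We now show that every projective $C_\alpha$-module has a bounded resolution.

Attach to a sequence $\mathbf i$ the points $(a,\theta(\alpha_{i_1}+\dots+\alpha_{i_a}))$ for $0\le a\le|\alpha|$. Their upper convex hull is the *polygon* of $\mathbf i$. Its corners cut $\mathbf i$ into semistable sequences of strictly decreasing slopes. The sequence $\pi$ of their weights is the *type* of $\mathbf i$.

Order the types of weight $\alpha$ totally, so that a larger area under the polygon comes later. The first type is $(\alpha)$. Let $J_{>\pi}$ be the ideal generated by the $e(\mathbf i)$ of type later than $\pi$. Put
$$C_\pi=\bigotimes_jC_{\gamma_j},\qquad\bar R=R_\alpha/J_{>\pi},\qquad e=e_\pi .$$

**Lemma 3.3.** *We have $\bar Re\cong R_\alpha e\otimes_{R_\pi}C_\pi$ and $e\bar Re=C_\pi$. The left $C_\pi$-module $e\bar R$ is projective, and multiplication $\bar Re\otimes_{C_\pi}e\bar R\to\bar R$ is injective.*

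*Proof.* A concatenation of sequences of weights $\gamma_1,\dots,\gamma_m$ passes through all corners of the polygon of $\pi$. If one of these sequences is unstable, the concatenation also rises above that polygon, so it has a later type. Hence $\bar Re$ is a quotient of $M=R_\alpha e\otimes_{R_\pi}C_\pi$.

Now take a shuffle of semistable sequences of weights $\gamma_j$ and slopes $\mu_j$. A prefix containing $a_j$ letters from the $j$-th sequence has $\theta\le\sum a_j\mu_j$. The slopes strictly decrease, so the shuffle stays weakly below the polygon. It meets every corner only if it is the trivial shuffle. By (R1), it follows that $J_{>\pi}M=0$ and $eM=C_\pi$.

This proves the first two assertions. Applying the anti-involution shows that $e\bar R$ is free over $C_\pi$ on the reversed shuffles.

For injectivity, divide the positions into blocks according to $\pi$. We first claim:

$(*)$ *If $a$ and $b$ lie in different blocks, then $x_a-x_b$ is not a zero divisor in $C_\pi$.*

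Indeed, the defining relations are invariant under simultaneous translation of the dots. Adding a variable $z$ to all dots in the block of $a$ thus gives an injective homomorphism $C_\pi\to C_\pi[z]$. It sends $x_a-x_b$ to a monic polynomial, which proves $(*)$.

Let $D$ be the product of the $x_a-x_b$ with $a<b$ in different blocks. It is central in $C_\pi$.

We use the intertwiners of [KKK]. Put $\varphi_ae(\mathbf i)=(\psi_ax_a-x_a\psi_a)e(\mathbf i)$ if $i_a=i_{a+1}$, and $\varphi_ae(\mathbf i)=\psi_ae(\mathbf i)$ otherwise. They satisfy $\varphi_ax_b=x_{s_a(b)}\varphi_a$. In the two cases $\varphi_a^2e(\mathbf i)$ equals $e(\mathbf i)$ and $Q_{i_ai_{a+1}}(x_a,x_{a+1})e(\mathbf i)$, respectively.

For a shuffle $w$, let $\varphi_w$ be the product along a reduced expression, and $\varphi'_w$ the reversed product. Put $c_{vw}=e\varphi'_v\varphi_we\in C_\pi$. On each idempotent, $c_{ww}$ is up to sign a product of differences as in $(*)$. So $c_{ww}$ is not a zero divisor.

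Suppose $v\ne w$. Then $\sigma=v^{-1}w$ does not preserve some block $\mathsf b$. Symmetric polynomials in the dots of $\mathsf b$ are central in $C_\pi$, so
$$\prod_{b\in\mathsf b}(t-x_b)\,c_{vw}=c_{vw}\prod_{b\in\mathsf b}(t-x_b)=\prod_{b\in\sigma(\mathsf b)}(t-x_b)\,c_{vw}.$$
In the two outer expressions substitute $t=x_a$ on the left, with $a\in\sigma(\mathsf b)\setminus\mathsf b$. By $(*)$ we get $c_{vw}=0$.

Let $u\in e\bar R$ satisfy $u\bar Re=0$. The elements $e\varphi'_w$ are triangular in the basis of reversed shuffles, with diagonal coefficients dividing $D$. Hence $D^Nu=\sum_vu_v\varphi_v'$ for some $N$ and some $u_v\in C_\pi$. Multiplying by $\varphi_we$ gives $u_wc_{ww}=0$. So every $u_w$ vanishes, and therefore $u=0$.

Thus $e\bar R$ embeds in the $C_\pi$-dual of the projective right module $\bar Re$. The composite
$$\bar Re\otimes_{C_\pi}e\bar R\longrightarrow\bar R\longrightarrow\mathrm{END}_{C_\pi}(\bar Re)$$
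is therefore injective. $\square$

Call a projective $R_\alpha$-module *unstable* if it is a summand of a sum of shifts of modules $R_\alpha e(\mathbf i)$ with $\mathbf i$ unstable. A *standard module of type $\pi$* is a module induced from a projective $C_\pi$-module.

**Proposition 3.4.**

1. *Every unstable projective has a finite filtration by standard modules of types $\pi\neq(\alpha)$.*
2. *Every projective $C_\alpha$-module has a finite projective resolution over $R_\alpha$ that starts with its projective cover and has all other terms unstable.*
3. *$\mathrm{HOM}(A,A'[m])=0$ for $A,A'\in\mathcal C$ and $m\neq0$.*
4. *$\mathcal C$ is closed under $\circ$.*
5. *Let $A\in\mathcal C$. If $\theta(\beta)>0$, then $\operatorname{Res}_{\beta,\gamma}A$ is contractible. If $\theta(\beta)=0$, it is homotopy equivalent to a sum of external products of objects of $\mathcal C$.*

*Proof.* Let $f\in R_\alpha$ be a homogeneous idempotent. By Lemma 3.3, the submodules $J_{>\pi}f$ filter $R_\alpha f$ with standard subquotients $\bar Re\otimes_{C_\pi}e\bar Rf$. The subquotient of type $(\alpha)$ is $C_\alpha f$, which vanishes if $R_\alpha f$ is unstable. This proves (1).

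A standard module of type $\pi$ is a sum of shifts of modules $R_\alpha f/J_{>\pi}f$, with $f$ an idempotent of $R_\pi$. The submodule $J_{>\pi}f$ is filtered by standard modules of later types. If $\pi\ne(\alpha)$, then $R_\alpha f$ is unstable. By descending induction and the horseshoe lemma, standard modules of type $\pi\ne(\alpha)$ have finite resolutions by unstable projectives. The same step for $\pi=(\alpha)$ gives (2).

Unstable projectives have no nonzero maps to $C_\alpha$-modules, so (2) implies (3).

Suppose $\theta(\beta)=\theta(\gamma)=0$. A shuffle of semistable sequences of weights $\beta$ and $\gamma$ is semistable, and a concatenation with an unstable factor is unstable. As at the start of the proof of Lemma 3.3, this gives
$$C_\beta\circ C_\gamma\cong C_{\beta+\gamma}e_{(\beta,\gamma)},$$
which proves (4). By (R1) and the anti-involution, $e_{(\beta,\gamma)}C_{\beta+\gamma}$ is projective over $C_\beta\otimes C_\gamma$. If instead $\theta(\beta)>0$ and $\theta(\beta+\gamma)=0$, this module is zero by definition. Exactness of restriction and (R4) now give (5). $\square$

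## 4. Two normal forms

We describe the 2-morphisms between products $\mathcal E_A\mathcal F_B$, and then those between products $\mathcal F_B\mathcal E_A$. The source weight $\lambda$ is fixed and omitted from the notation.

Let $A,B,A',B'\in\mathcal P$ have weights $\alpha,\beta,\alpha',\beta'$, with $\alpha-\beta=\alpha'-\beta'$. For $\nu\in Q^+$ put $\nu'=\alpha'-\alpha+\nu$. Take $S,T,Z,W\in\mathcal P$ of weights $\alpha-\nu$, $\beta-\nu$, $\nu$, $\nu'$, and morphisms
$$a\colon A\to S\circ Z,\qquad b\colon T\circ Z\to B,\qquad a'\colon S\circ W\to A',\qquad b'\colon B'\to T\circ W .$$
They define a 2-morphism
$$\mathcal E_A\mathcal F_B\xrightarrow{a,b}\mathcal E_S\mathcal E_Z\mathcal F_Z\mathcal F_T\xrightarrow{\rm cap}\mathcal E_S\mathcal F_T\xrightarrow{\rm cup}\mathcal E_S\mathcal E_W\mathcal F_W\mathcal F_T\xrightarrow{a',b'}\mathcal E_{A'}\mathcal F_{B'}.\tag{4.1}$$
Its diagram has four bands. The bands $S$ and $T$ run from bottom to top, $Z$ is a cap, and $W$ is a cup. We call the first half of (4.1) a *cap map* and the second half a *cup map*.

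Put
$$L_\nu=\mathrm{HOM}\big({}^*\!\operatorname{Res}_{\alpha-\nu,\nu}A\boxtimes{}^*\!\operatorname{Res}_{\beta-\nu,\nu'}B',\ \operatorname{Res}_{\alpha-\nu,\nu'}A'\boxtimes\operatorname{Res}_{\beta-\nu,\nu}B\big).$$
The four tensor factors on each side are matched according to their bands. We set $L_\nu=0$ if one of the band weights is not in $Q^+$.

**Lemma 4.1.** *The composites (4.1), with bubbles in the rightmost region, define an isomorphism*
$$\bigoplus_\nu L_\nu\otimes\Pi\ \cong\ \mathrm{HOM}(\mathcal E_A\mathcal F_B,\mathcal E_{A'}\mathcal F_{B'}),$$
*natural in $A,B,A',B'$.*

*Proof.* Take the tensor product of the four spaces containing $a,b,a',b'$, and sum over $S,T,Z,W$. Identify the two ways of applying a morphism in any one band. By (R3) and the Yoneda lemma, the result is $L_\nu$. By (U1), the composite (4.1) respects these identifications. This defines a natural map.

To prove that it is bijective, we may assume that $A,B,A',B'$ are given by sequences. By (R1), a basis of $L_\nu$ is obtained by choosing a shuffle at each of the four ends and a dotted reduced permutation diagram in each band. As $\nu$ varies, the underlying diagrams realize every matching of the endpoints exactly once.

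Two strands in the same band do not cross within the shuffles. Two different bands share at most one end. So no two strands cross twice, and no strand crosses itself. By (U2), these diagrams form a $\Pi$-basis. $\square$

**Lemma 4.2.** *Suppose $\alpha=\alpha'$ and $\beta=\beta'$. The summands with $\nu\ne0$ together consist exactly of the 2-morphisms that factor through sums of shifted words with fewer than $|\alpha|+|\beta|$ letters.*

*Proof.* One inclusion is visible in (4.1). For the other, (U3) lets us assume that the 2-morphism factors through a shorter product $\mathcal E_S\mathcal F_T$.

Apply Lemma 4.1 to both factors. We obtain a sum of terms, each consisting of a cap map, then a 2-morphism between two shorter products, then a cup map. Apply Lemma 4.1 to the middle 2-morphism. A composite of cap maps is a cap map, and likewise for cup maps. So every term becomes a $\Pi$-linear combination of composites (4.1) with $\nu\ne0$. $\square$

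Both lemmas hold for the products $\mathcal F_B\mathcal E_A$, with the same proofs. In that case the caps and cups attach to the first factors. One uses $a\colon A\to Z\circ S$ and $b\colon Z\circ T\to B$, and similarly for $a'$ and $b'$.

By naturality, Lemma 4.1 extends to bounded complexes $A,B,A',B'$. It then decomposes the $\mathrm{HOM}$ complex as a direct sum of complexes $L_\nu\otimes\Pi$.

**Proposition 4.3.** *Let $A,B,A',B'\in\mathcal C$. In either normal form the following hold.*

1. *$L_\nu$ is acyclic unless $\theta(\nu)=0$.*
2. *If $\theta(\nu)=0$, the cohomology of $L_\nu$ is concentrated in degree zero. It is spanned by composites (4.1) of chain maps, with $S,T,Z,W\in\mathcal C$.*

*Proof.* Consider the first normal form, and use Proposition 3.4(5).

If $\theta(\nu)>0$, then ${}^*\!\operatorname{Res}_{\alpha-\nu,\nu}A$ is contractible, since it is the swap of $\operatorname{Res}_{\nu,\alpha-\nu}A$. If $\theta(\nu)<0$, then $\theta(\beta-\nu)>0$, so $\operatorname{Res}_{\beta-\nu,\nu}B$ is contractible. In the second normal form the roles of the two signs are exchanged. This proves (1).

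If $\theta(\nu)=0$, then $\theta$ vanishes on all four band weights. Each of the four restrictions is then a sum of external products of objects of $\mathcal C$, up to homotopy. By the Künneth formula and Proposition 3.4(3), the cohomology of $L_\nu$ lies in degree zero. It is spanned by tensor products of four morphisms in $\mathcal C$, composed with projections to and inclusions of these summands. Under the adjunctions (R3), these are composites (4.1). $\square$

**Proposition 4.4.** *Let $A,B\in\mathcal C$. Then $\mathcal F_B\mathcal E_A$ is a summand of a sum of grading shifts of products $\mathcal E_S\mathcal F_T$ with $S,T\in\mathcal C$. The same holds with the two orders exchanged.*

*Proof.* We prove the first statement; the second is symmetric. We use induction on $|\alpha|+|\beta|$. If $\alpha$ or $\beta$ is zero, there is nothing to prove.

Let $\bar{\mathcal U}$ be the category of 1-morphisms from $\lambda$ to $\lambda+\alpha-\beta$, modulo the 2-morphisms that factor through words with fewer than $|\alpha|+|\beta|$ letters. We first construct a chain map
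$$s\colon\mathcal F_B\mathcal E_A\longrightarrow\mathcal E_A\mathcal F_B$$
that becomes invertible in $K^b(\bar{\mathcal U})$. This takes an argument, because the crossing of two bands does not commute with the differentials.

By (R2) and adjunction there is a surjection of complexes
$$m\colon\mathrm{HOM}(A\circ B,B\circ A)\longrightarrow\mathrm{HOM}(A\boxtimes B,A\boxtimes B).$$
Let $M$ and $N$ be the modules resolved by $A$ and $B$. Then $\operatorname{Res}_{\alpha,\beta}(N\circ M)$ is a $C_\alpha\otimes C_\beta$-module, and $M\boxtimes N$ is a projective one. So the surjection (R2) splits. Hence there is a chain map $t\colon A\circ B\to B\circ A$ with $m(t)$ homotopic to the identity.

Bending both ends of the $B$-band gives a map of complexes
$$\mathrm{HOM}(A\circ B,B\circ A)\longrightarrow\mathrm{HOM}(\mathcal F_B\mathcal E_A,\mathcal E_A\mathcal F_B).$$
Let $s$ be the image of $t$.

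A Mackey term in $\ker m$ has a nonempty band from the source $A$ to the target $B$, a band from the source $B$ to the target $A$, and two bands that cross. After bending, the first band is a cap and the second is a cup. The diagram then factors through the shorter word formed by the two crossing bands.

So, modulo shorter words, bending factors through $m$. It sends the identity to the sideways crossing of the whole bands, up to a sign on each term. By (U3) that crossing is invertible in $\bar{\mathcal U}$. Thus $s$ is invertible in $K^b(\bar{\mathcal U})$.

Starting from $B\circ A\to A\circ B$ and bending the other way gives a chain map $s'\colon\mathcal E_A\mathcal F_B\to\mathcal F_B\mathcal E_A$ with the same property.

By Lemma 4.2, the map
$$\mathrm{END}_{K^b(\mathcal U)}(\mathcal F_B\mathcal E_A)\longrightarrow\mathrm{END}_{K^b(\bar{\mathcal U})}(\mathcal F_B\mathcal E_A)$$
is the projection onto the summand $\nu=0$. In particular it is surjective. So there is an endomorphism $u$ such that $1-us's$ lies in the summands with $\nu\ne0$.

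By Proposition 4.3, this difference factors through a sum of shifts of products $\mathcal F_T\mathcal E_S$, with $S,T\in\mathcal C$ of smaller total height. Therefore $\mathcal F_B\mathcal E_A$ is a summand of a sum of shifts of $\mathcal E_A\mathcal F_B$ and of these smaller products. Induction finishes the proof. $\square$

**Theorem 4.5.** *Every 1-morphism of $\mathcal U^\theta$ is a summand of a sum of shifts of products $\mathcal E_A\mathcal F_B$ with $A,B\in\mathcal C$. The same holds with products $\mathcal F_B\mathcal E_A$. For any two parallel 1-morphisms $Y,Y'$ of $\mathcal U^\theta$,*
$$\mathrm{HOM}_{K^b(\mathcal U)}(Y,Y'[m])=0\qquad\text{for all }m\ne0 .$$

*Proof.* The first two assertions follow from Propositions 3.4(4) and 4.4. The last then follows from Proposition 4.3. $\square$

## 5. The Grothendieck group

The category $K^b(\mathcal U)$ is idempotent complete, and its morphism spaces of a fixed degree are finite-dimensional. So $\mathcal U^\theta$ is Krull–Schmidt. Let $K_0(\mathcal U^\theta)$ be its split Grothendieck ring. The Euler characteristic defines a homomorphism
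$$\chi\colon K_0(\mathcal U^\theta)\longrightarrow K_0(\mathcal U)=\dot{\mathbf U}_{\mathcal A}.$$
Let $\mathbf B$ be a set of representatives for the indecomposable objects of $\mathcal C$, up to grading shift.

**Lemma 5.1.** *The classes $[A]$, $A\in\mathbf B$, form an $\mathcal A$-basis of $\mathbf U^+_\theta\cap\mathbf U^+_{\mathcal A}$. Moreover*
$$\operatorname{ch}\mathbf U^+_\theta=\prod_{\alpha>0,\ \theta(\alpha)=0}(1-e^\alpha)^{-\operatorname{mult}\alpha}.\tag{5.1}$$

*Proof.* Fix $\alpha$ with $\theta(\alpha)=0$. By Proposition 3.4(5), each $[A]$ lies in $\mathbf U^+_\theta$. By Proposition 3.4(2), $[A]$ is the class of the projective cover of a simple $C_\alpha$-module plus a combination of unstable projectives. So the $[A]$ are linearly independent, and a combination of them lies in $\mathbf U^+_{\mathcal A}$ only if its coefficients lie in $\mathcal A$.

In weight $\alpha$, the space $\mathbf U^+_\theta$ is the orthogonal complement of
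$$N_\alpha=\sum_{\theta(\beta)>0}\mathbf U^+_\beta\mathbf U^+_{\alpha-\beta}.$$
In a type $\pi\ne(\alpha)$ the first slope is positive. By Proposition 3.4(1) and (2), the class of every unstable projective therefore lies in $N_\alpha$. So the codimension of $N_\alpha$ is at most the number of simple $C_\alpha$-modules, and the $[A]$ span.

Let $s_\gamma$ be the number of simple $C_\gamma$-modules, up to shift. By Lemma 3.3, the simple $R_\gamma$-modules are in bijection with the simple modules of the algebras $C_\pi$, where $\pi$ runs over the types of weight $\gamma$. Hence
$$\prod_{\alpha>0}(1-e^\alpha)^{-\operatorname{mult}\alpha}=\operatorname{ch}\mathbf U^+=\prod_{\mu\in\mathbb R}\Big(1+\sum_{\gamma\text{ of slope }\mu}s_\gamma e^\gamma\Big).$$
Taking logarithms and keeping the terms of slope zero gives (5.1). $\square$

**Theorem 5.2.** *For every symmetric Kac–Moody algebra, every $\theta$ and every field $\Bbbk$, the map $\chi$ is an isomorphism*
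$$K_0(\mathcal U^\theta)\ \cong\ \dot{\mathbf U}^\theta_{\mathcal A}.$$
*Up to shift, the indecomposable 1-morphisms are indexed by $\mathbf B\times\mathbf B\times X$. Their classes form a basis with structure constants in $\mathbb N[q,q^{-1}]$.*

*Proof.* Let $A,B\in\mathbf B$. By Lemma 4.2, the summands with $\nu\ne0$ form an ideal of $\mathrm{END}(\mathcal E_A\mathcal F_B)$. The quotient is
$$\mathrm{END}(A)\otimes\mathrm{END}(B)^{\rm op}\otimes\Pi .$$
Its degree zero part is local. For the first two factors this follows from absolute simplicity in (R4). The ideal generated by bubbles of positive degree has nilpotent degree zero part, because the gradings are bounded below.

So exactly one indecomposable summand of $\mathcal E_A\mathcal F_B$ survives in this quotient. By Proposition 4.3, the identity of every other summand factors through shifts of products $\mathcal E_S\mathcal F_T$, with $S,T\in\mathcal C$ of smaller total height. Each of these other summands is therefore a summand of such a product.

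By Theorem 4.5 and induction on the height, every indecomposable is a shift of the surviving summand for some $(A,B,\lambda)$. The same induction shows that the classes $[\mathcal E_A\mathcal F_B\mathbf 1_\lambda]$ span $K_0(\mathcal U^\theta)$.

Their images $[A]\,\Omega([B])\,1_\lambda$ form a basis of $\dot{\mathbf U}^\theta_{\mathcal A}$, by Lemma 5.1 and the triangular decomposition of $\dot{\mathbf U}$. So $\chi$ is an isomorphism onto $\dot{\mathbf U}^\theta_{\mathcal A}$. The surviving summands are related to this basis by a unitriangular matrix, so they are pairwise distinct. Positivity holds in any split Grothendieck ring. $\square$

**Theorem 5.3.** *For $\widehat{\mathfrak{sl}}_{n+1}$ with $n\ge2$, and $\theta$ as in (2.1),*
$$K_0(\mathcal U^\theta)\otimes_{\mathcal A}\mathbb Q(q)\ \cong\ \dot{\mathbf U}(\widehat{\mathfrak{gl}}_n).$$

*Proof.* By Theorem 5.2 we have to identify $\dot{\mathbf U}^\theta$.

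The real roots with $\theta=0$ are those of $\widehat{\mathfrak{sl}}_n$, with simple roots $\beta_i$. The root $r\delta$ has multiplicity $n$, which is one more than in $\widehat{\mathfrak{sl}}_n$. Write $\mathbf f=\mathbf U^+(\widehat{\mathfrak{sl}}_n)$. Then (5.1) reads
$$\operatorname{ch}\mathbf U^+_\theta=\operatorname{ch}\mathbf f\cdot\prod_{r\ge1}(1-e^{r\delta})^{-1}.\tag{5.2}$$

The elements $e_i=E_i$ for $i<n$ and $e_n=E_nE_{n+1}-qE_{n+1}E_n$ are primitive. On monomials in them, the form agrees with Lusztig's form for $\widehat{\mathfrak{sl}}_n$, up to a nonzero scalar in each weight. By anisotropy, they generate the free algebra modulo the radical of that form. This quotient is $\mathbf f$.

Let $z$ be primitive of weight $r\delta$, and let $x$ be any primitive element. Since $\delta$ is orthogonal to all roots, $zx-xz$ is primitive. It is also a sum of products, so it vanishes. Thus $z$ is central in $\mathbf U^+_\theta$. The adjoint of multiplication by $z$ is a derivation. It kills the primitive elements of other weights and sends $z$ to $(z,z)\ne0$.

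Suppose that nonzero primitive elements $z^+_1,\dots,z^+_{r-1}$ of weights $\delta,\dots,(r-1)\delta$ have been chosen. The derivations show that
$$\mathbf f\otimes\mathbb Q(q)[z^+_1,\dots,z^+_{r-1}]\longrightarrow\mathbf U^+_\theta$$
is injective. By (5.2), it is bijective in all weights below $r\delta$, and its image has codimension one in weight $r\delta$. That image contains all products of lower elements, so its orthogonal complement is spanned by a primitive element $z_r^+$. By induction and (5.2),
$$\mathbf U^+_\theta=\mathbf f\otimes\mathbb Q(q)[z_1^+,z_2^+,\dots].$$

The primitive elements of each weight $\beta_i$ or $r\delta$ form a line. So $\omega\Omega$ preserves each of these lines, and $(x,\omega\Omega(x))\neq0$ for every generator $x$. By Lemma 2.2, suitable multiples $f_i$ of $\Omega(e_i)$ and $z_r^-$ of $\Omega(z_r^+)$ satisfy the remaining relations of Definition 2.3.

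We obtain a homomorphism $\dot{\mathbf U}(\widehat{\mathfrak{gl}}_n)\to\dot{\mathbf U}^\theta$. The ordered products of basis elements of the two halves span its source, and they map to a basis of its target. So it is an isomorphism. $\square$

We finish with the highest weight modules, still in the setting of (2.1). Let $\Lambda$ be a dominant weight of $\widehat{\mathfrak{sl}}_{n+1}$ of level $k>0$. Every dominant $\widehat{\mathfrak{sl}}_n$-weight of positive level is the restriction of such a weight.

The 2-category $\mathcal U$ acts on the category $\mathcal V(\Lambda)$ of projective modules over the cyclotomic quiver Hecke algebras [KK, We3]. This category categorifies the simple $\mathbf U$-module of highest weight $\Lambda$. It contains an object $v$ of weight $\Lambda$ with $\mathrm{END}(v)=\Bbbk$ and $\mathcal E_iv=0$ for all $i$.

Let $\mathcal V^\theta(\Lambda)\subset K^b(\mathcal V(\Lambda))$ consist of the sums of summands of the objects $Yv$, with $Y$ in $\mathcal U^\theta$.

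**Theorem 5.4.** *The additive 2-representation $\mathcal V^\theta(\Lambda)$ has no morphisms of nonzero homological degree. Its split Grothendieck group, tensored with $\mathbb Q(q)$, is the simple $\dot{\mathbf U}(\widehat{\mathfrak{gl}}_n)$-module of highest weight $\Lambda$.*

*Proof.* Let $Y$ be a 1-morphism of $\mathcal U^\theta$ from $\Lambda$ to $\Lambda$. By Theorem 4.5, it is a summand of a sum of shifts of products $\mathcal F_B\mathcal E_A$, with $A$ and $B$ of equal weight. Each such product either kills $v$ or is a sum of shifts of $\mathbf 1_\Lambda$.

Hence $\mathrm{HOM}(v,Yv[m])=0$ for $m\ne0$, and the map $\mathrm{HOM}(\mathbf 1_\Lambda,Y)\to\mathrm{HOM}(v,Yv)$ is surjective. By adjunction, the first assertion follows and the functor $Y\mapsto Yv$ is full.

A full functor between Krull–Schmidt categories sends indecomposables to indecomposables or to zero. So the Grothendieck group is generated by $[v]\ne0$ as a module. This vector is killed by all $e_i$ and $z_r^+$.

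All weights that occur are weights of $\mathcal V(\Lambda)$, so the $f_i$ act nilpotently on $[v]$. Thus $[v]$ generates the simple integrable $\dot{\mathbf U}(\widehat{\mathfrak{sl}}_n)$-module $L(\Lambda)$ [Lu, §6.2]. The whole module is then a nonzero quotient of
$$L(\Lambda)\otimes\mathbb Q(q)[z_1^-,z_2^-,\dots].$$
This tensor product is simple, because $[rk]\ne0$ for every $r\ge1$. $\square$

For $k=1$ the module in Theorem 5.4 is the $q$-Fock space.
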